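\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\T{{\mathbb{T}^d}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\pp{\partial}
\def\vf{\varphi}
\def\one{\mathbf{1}}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}
\def\<{\langle}
\def\>{\rangle}

\title{Nonequilibrium fluctuations for degenerate\\ Fokker--Planck equations: The porous medium equation and the Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove a nonequilibrium central limit theorem, in every dimension, for zero-range particle systems whose density converges to a solution of a degenerate Fokker--Planck equation $\rho_t-\Delta\beta(\rho)=0$. It covers the porous medium equation, with the number of particles per site diverging arbitrarily slowly, and the one-phase Stefan problem, as the limit of internal DLA. The density may vanish on open sets, the time horizon is arbitrary, and no regularity of the free boundary is assumed. The limit covariance is identified by a uniqueness theorem for the linearized equation with a weak Dirichlet condition on the free boundary. The main tool is an exact integration by parts formula for the law of the system out of equilibrium. As an application, the internal DLA cluster is shown to have Gaussian fluctuations carried by the free boundary.
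\end{abstract}

\section{Introduction}

Consider the nonlinear Fokker--Planck equation
\begin{equation}\label{pde}
\begin{array}{l}
\rho_t(t,x)-\Delta\beta(\rho(t,x))=0,\quad (t,x)\in(0,\infty)\times\T,\\
\rho(0,x)=\rho_0(x),\quad x\in\T,
\end{array}
\end{equation}
where $\T=\mathbb R^d/\mathbb Z^d$, $d\ge1$, and $\beta$ is nondecreasing with $\beta(0)=\beta'(0)=0$. It governs the time marginals of the McKean--Vlasov equation of Nemytskii type
\begin{equation}\label{sde}
dX(t)=\sqrt{\frac{2\beta(\rho(t,X(t)))}{\rho(t,X(t))}}\,dB(t).
\end{equation}
Bounded distributional solutions to \eqref{pde} are unique by Brezis and Crandall \cite{BC}. Barbu and R\"ockner \cite{BR} extended this to equations with drift and derived weak uniqueness for \eqref{sde} in the degenerate case. These equations are meant to describe large systems of particles. We ask here how such a system fluctuates when the diffusion degenerates.

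The system we study is the lattice version of \eqref{sde}. Let $\mathbb T_N=N^{-1}\mathbb Z^d/\mathbb Z^d$ and $K=K_N\ge1$. Let $\eta_t(x)$ be the number of particles at $x\in\mathbb T_N$, and set $\rho^N=\eta/K$. Each particle jumps to each neighbouring site at rate $N^2\beta(\rho^N)/\rho^N$, evaluated at its position. Thus $\eta$ is the zero-range process with generator
\begin{equation}\label{gen}
\mathcal LF(\xi)=N^2\sum_x\sum_{y\sim x}g(\xi(x))\big(F(\xi-\delta_x+\delta_y)-F(\xi)\big),\quad g(k)=K\beta\Big(\frac kK\Big).
\end{equation}
The following hypotheses are in force throughout.
\begin{itemize}
\item[(i)] One of the following two cases holds.
\begin{itemize}
\item[(P)] $K_N\to\infty$, $\beta\in C^1([0,\infty))\cap C^\infty((0,\infty))$, $\beta(0)=\beta'(0)=0$ and, for some $m_1,m_2>0$,
$$0<m_1\beta(r)\le r\beta'(r)\le m_2\beta(r),\quad\forall r>0.$$
\item[(S)] $K_N=1$ and $\beta(r)=(r-1)^+$.
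\end{itemize}
\item[(ii)] $z_0\ge0$ is Lipschitz on $\T$, $z_0\not\equiv0$, and $\pp\{z_0>0\}$ is Lebesgue null. We set $\rho_0=\beta^{-1}(z_0)$ on $\{z_0>0\}$ and $\rho_0=0$ elsewhere.
\item[(iii)] The variables $\eta_0(x)$ are independent, and $\eta_0(x)=0$ if $z_0(x)=0$. Otherwise, the law $p_x$ of $\eta_0(x)$ is the local equilibrium determined by
\begin{equation}\label{le}
g(k+1)p_x(k+1)=Kz_0(x)p_x(k),\quad\forall k\ge0.
\end{equation}
\end{itemize}
Case (P) contains the porous medium equation $\beta(r)=r^m$ for all $m>1$. Here $K_N\to\infty$ is needed for \eqref{pde} to be the limit equation, but no rate is imposed. In case (S), the first particle to reach a site stays there and all other particles perform independent random walks. This is internal DLA, and \eqref{pde} is the one-phase Stefan problem \cite{GQ}.

Let $\rho$ be the bounded distributional solution to \eqref{pde}, taken weakly continuous in $t$. We set
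$$z=\beta(\rho),\qquad \Omega=\{(t,x);\ t>0,\ z(t,x)>0\},\qquad a=\beta'(\rho)\one_{\{z>0\}}.$$
We shall use the classical fact that \emph{$z$ is continuous on $(0,\infty)\times\T$} (see \cite{Sa} for (P) and \cite{CE,DB} for (S)). Hence $\Omega$ is open. By interior parabolic regularity, $z$ and $a>0$ are smooth in $\Omega$, and
\begin{equation}\label{zeq}
z_t=a\Delta z\quad\text{in }\Omega.
\end{equation}
With $n=KN^d$ and $j^N=\beta(\rho^N)$, the fluctuation fields of the density and of the integrated jump rate are
$$Y^N_t(\phi)=\sqrt n\,\<\rho^N(t)-\E\rho^N(t),\phi\>,\qquad U^N_t(h)=\sqrt n\int_0^t\<j^N(s)-\E j^N(s),h\>\,ds.$$
Fluctuating hydrodynamics \cite{Sp} predicts that $Y^N$ converges to a solution of
\begin{equation}\label{spde}
dY=\Delta(aY)\,dt-{\rm div}(\sqrt{2z}\,dW),
\end{equation}
where $W$ is an $\mathbb R^d$-valued space-time white noise. At the free boundary, however, $aY$ is the product of a distribution with a nonsmooth function, which is discontinuous in case (S). We give \eqref{spde} a meaning through the following dual problem.

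\begin{definition}\label{def}\rm
Let $\tau>0$ and $h\in C(\T)$. A function $\psi\in L^1_{\rm loc}(\Omega)$, vanishing for $t>\tau$, is an \emph{admissible solution} to $\psi_t+\Delta(a\psi)=0$, $\psi(\tau)=h$, if
\begin{gather}
\iint_\Omega\psi(\chi_t-a\Delta\chi)\,dx\,dt=\int_\T h\chi(\tau)\,dx,\quad\forall\chi\in C_0^\infty(\Omega),\label{weak}\\
B_\delta(\psi):=\frac1\delta\iint_{\{\delta<z<2\delta\}}a|\psi|\,|\nabla z|^2dx\,dt\to0\quad\text{as }\delta\to0.\label{bc}
\end{gather}
\end{definition}

Condition \eqref{bc} is a Dirichlet condition which makes sense for an arbitrary free boundary.

This paper has three aims. The first is to show that there is exactly one admissible solution $\psi^{\tau,h}$ (Theorem \ref{lin}). We extend it by zero outside $\Omega$ and set
\begin{equation}\label{vdef}
v^{\tau,h}(t)=\int_t^\infty a(s)\psi^{\tau,h}(s)\,ds,\qquad v^{0,h}=0.
\end{equation}
Let $\sigma_0^2=z_0/\beta'(\rho_0)$ on $\{z_0>0\}$ and $\sigma_0=0$ elsewhere. Let $W_0$ be a white noise on $\T$, independent of $W$, and define
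\begin{equation}\label{G}
G(f)=\int_\T\sigma_0f(0)\,dW_0+\int_0^\infty\!\!\int_\T\sqrt{2z}\,\nabla f\cdot dW.
\end{equation}
The second and main aim is to prove that \emph{in every dimension $(Y^N,U^N)$ converges in law to the Gaussian field
\begin{equation}\label{limit}
Y_t(\phi)=G\big(\one_{[0,t]}\phi+v^{t,\Delta\phi}\big),\qquad U_t(h)=G(v^{t,h})
\end{equation}}
(Theorem \ref{clt}). The third is to show that this field solves \eqref{spde} in $\Omega$ and that, in case (S), it has a nonzero part carried by the free boundary (Theorem \ref{fb} and Corollary \ref{idla}).

Equilibrium fluctuations of zero-range processes go back to Brox and Rost \cite{BrR}. Out of equilibrium, the central limit theorem is a long-standing problem even for uniformly parabolic limits (see \cite{Sp} and \cite[Chapter 11]{KL}). Chang and Yau \cite{CY} treated the Ginzburg--Landau model for $d=1$. For $d\le3$, Jara and Menezes \cite{JM} treated weakly asymmetric exclusion, and Landim and Sethuraman \cite{LS} treated gradient exclusion processes. The method of \cite{JM} compares the system with product measures built on a smooth profile which stays away from the vacuum. No such profile is available here.

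For degenerate limits, Gravner and Quastel \cite{GQ} derived the Stefan problem from internal DLA. Gess and Heydecker \cite{GH} proved the law of large numbers and large deviations for \eqref{gen} with $\beta(r)=r^m$, assuming $K_N^{\min(1,m/2)}\ge cN^2$. A law of large numbers for continuous particle systems is given in \cite{KP}, and a central limit theorem for conservative SPDEs in \cite{CF}. As regards free boundaries, Jerison, Levine and Sheffield \cite{JLS} obtained Gaussian fluctuations for internal DLA grown from a point source, where the limit shape is a ball. See also \cite{BFH} for the one-dimensional supercooled Stefan problem. We know of no earlier central limit theorem for particles around a multidimensional porous medium flow with vacuum, or around a general multidimensional Stefan flow.

Two ingredients of the proof are borrowed. Expressing variances through a random walk in the environment generated by the system is the idea of Helffer and Sj\"ostrand, as developed in \cite{NS,GOS}. Here that walk is the second-class particle. The energy estimate we use for it is the dual form of the $H^{-1}$ estimate in \cite{BC,BR}, and needs no ellipticity. The new ingredient is Theorem \ref{ibp}, which extends the equilibrium identity \eqref{le} to all times. It replaces the entropy estimates and the one- and two-block estimates, and it also yields the boundary condition \eqref{bc}.

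\bigskip\noindent{\bf Notation.} We write $L^p=L^p(\T)$, with norm $|\cdot|_p$, and $\<\cdot,\cdot\>$ for the inner product of $L^2$. The Sobolev spaces on $\T$ are denoted by $H^k$. We set $Q_T=(0,T)\times\T$, $\Lambda=|z_0|_\infty$ and $\mathcal F_t=\sigma(\eta_s;\,s\le t)$. Lattice functions are taken constant on the cubes $x+[0,1/N)^d$. Test functions entering lattice expressions are replaced by their averages over these cubes. By $\nabla_N$ we denote the vector of forward difference quotients, and
$$\Delta_Nf(x)=N^2\sum_{y\sim x}(f(y)-f(x)),\qquad\Gamma(f)(x)=N^2\sum_{y\sim x}(f(y)-f(x))^2.$$
A sequence of lattice functions with $|f^N|_\infty+|\nabla_Nf^N|_2$ bounded is precompact in $L^2$. If it converges to $f$, then $f\in H^1$ and $\nabla_Nf^N\to\nabla f$ weakly in $L^2$. Constants $C$ do not depend on $N$, and $0/0:=0$.

\section{The integration by parts formula and the variance estimate}

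Set $\alpha(k)=g(k+1)-g(k)$ and $a^N(t,x)=\alpha(\eta_t(x))$. For each trajectory of $\eta$, and for $\tau>0$ and $h\in C(\T)$, we solve the linear systems
\begin{gather}
\pp_tZ^N=a^N\Delta_NZ^N,\qquad Z^N(0,x)=z_0(x),\ x\in\mathbb T_N,\label{Z}\\
\pp_tv^N=-a^N\psi^N,\qquad\psi^N=\Delta_Nv^N+h,\qquad v^N(\tau)=0.\label{v}
\end{gather}
Note that $Z^N(t)$ depends on the past of $\eta$, and $v^N(t)$ on its future.

\begin{theorem}\label{ibp}
For all $t\ge0$, $x\in\mathbb T_N$ and every function $H\ge0$ of the configuration,
\begin{equation}\label{palm}
\E\big[j^N(t,x)H(\eta_t-\delta_x)\big]=\E\big[Z^N(t,x)H(\eta_t)\big].
\end{equation}
\end{theorem}

The process $M^N_t=\sqrt n\big(\rho^N(t)-\rho^N(0)-\int_0^t\Delta_Nj^Nds\big)$ is a martingale, and
\begin{equation}\label{dec}
Y^N_t(\phi)=Y^N_0(\phi)+U^N_t(\Delta_N\phi)+\<M^N_t,\phi\>.
\end{equation}
For $\vf_0\in C^\infty(\T)$ and $\vf\in C^\infty(\overline Q_\tau)$, set
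$$G^N_\tau(\vf_0,\vf)=Y_0^N(\vf_0)+\int_0^\tau\<\vf(t),dM_t^N\>.$$
The stochastic integral has predictable bracket $\int_0^\tau\<j^N,\Gamma(\vf)\>dt$.

\begin{theorem}\label{var}
We have
\begin{equation}\label{key}
\begin{split}
\E\big|U^N_\tau(h)-G^N_\tau(\vf_0,\vf)\big|^2\le{}&C\big(\E|v^N(0)-\vf_0|_4^4\big)^{1/2}\\
&+\E\int_0^\tau\<Z^N,\Gamma(v^N-\vf)\>\,dt.
\end{split}
\end{equation}
Moreover, for $t\le T$,
\begin{equation}\label{varb}
\E|U^N_t(h)|^2\le C_T|h|^2_\infty,\qquad\E|Y^N_t(\phi)|^2\le C_T\|\phi\|^2_{C^2}.
\end{equation}
\end{theorem}

\noindent{\bf Proof of Theorem \ref{ibp}.} On functions $\mu$ of the configuration, define
$$I_x\mu(\xi)=g(\xi(x)+1)\mu(\xi+\delta_x),\qquad J_x\mu(\xi)=\one_{\{\xi(x)\ge1\}}\mu(\xi-\delta_x).$$
The operators $I_x$ commute with each other, and $I_xJ_y=J_yI_x$ for $x\ne y$. The operators $I_xJ_x$ and $J_xI_x$ are multiplication by $g(\xi(x)+1)$ and $g(\xi(x))$, respectively. The adjoint of $\mathcal L$ with respect to counting measure is
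$$\mathcal L^*=N^2\sum_w\sum_{y\sim w}J_w(I_y-I_w).$$
Therefore,
$$I_x\mathcal L^*=\mathcal L^*I_x+\alpha(\xi(x))N^2\sum_{y\sim x}(I_y-I_x).$$
Let $\mu_t(\xi)=\P(\eta_t=\xi)$. Then $q(t,x,\xi)=K^{-1}I_x\mu_t(\xi)$ solves
\begin{equation}\label{q}
\pp_tq=\mathcal L^*q+\alpha(\xi(x))\Delta_Nq,
\end{equation}
where $\mathcal L^*$ acts on $\xi$ and $\Delta_N$ on $x$. Since $Z^N$ is adapted and absolutely continuous, the product rule shows that $\tilde q(t,x,\xi)=\E[Z^N(t,x)\one_{\{\eta_t=\xi\}}]$ also solves \eqref{q}. By (iii), $q(0)=\tilde q(0)$. For each fixed number of particles in $\xi$, \eqref{q} is a finite linear system, so $q=\tilde q$. Multiplying by $H(\xi)$ and summing over $\xi$ gives \eqref{palm}. $\Box$

\medskip The proof of Theorem \ref{var} requires three lemmas.

\begin{lemma}\label{en}
We have $0\le Z^N\le\Lambda$, $Z^N=0$ on $\{a^N=0\}$, and
\begin{equation}\label{enZ}
|\nabla_NZ^N(t)|_2^2+2\int_0^t|\sqrt{a^N}\Delta_NZ^N|_2^2\,ds=|\nabla_NZ^N(0)|_2^2\to|\nabla z_0|_2^2.
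\end{equation}
If $0\le h\le1$ and $A_N=\|a^N\|_{L^1(Q_\tau)}$, then $\psi^N\ge0$ and
\begin{equation}\label{env}
\begin{gathered}
\frac12|\nabla_Nv^N(t)|_2^2+\int_t^\tau|\sqrt{a^N}\psi^N|_2^2\,ds\le|v^N(t)|_1\le A_N,\\
0\le v^N\le C(1+A_N).
\end{gathered}
\end{equation}
\end{lemma}

\noindent{\bf Proof.} The bounds on $Z^N$ follow from the maximum principle. The equality $a^N(t,x)=0$ occurs only in case (S), at a site which has been empty throughout $[0,t]$. There $Z^N(t,x)=z_0(x)=0$. Multiplying \eqref{Z} by $\Delta_NZ^N$ gives the identity in \eqref{enZ}. The limit follows from Rademacher's theorem and dominated convergence.

Next, $\pp_t\psi^N+\Delta_N(a^N\psi^N)=0$ and $\psi^N(\tau)=h$. This system preserves positivity backward in time, so $\psi^N\ge0$ and $v^N\ge0$. Multiplying \eqref{v} by $\psi^N$, we see that the left-hand side of \eqref{env} equals $\<h,v^N(t)\>$, which is at most $|v^N(t)|_1$. Consequently,
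$$|v^N(t)|_1=\int_t^\tau\<a^N,\psi^N\>ds\le A_N^{1/2}|v^N(t)|_1^{1/2}.$$
Finally, $\Delta_Nv^N\ge-1$ gives $v^N\le e^{\Delta_N}v^N+1\le C|v^N|_1+1$. Here we used that the kernel of $e^{\Delta_N}$ is bounded uniformly in $N$, as its Fourier series shows. $\Box$

\begin{lemma}\label{mom}
All moments of $\rho^N(t,x)$ and $a^N(t,x)$ are bounded uniformly in $N,t,x$. The variables $R^N(t,x)=Z^N(t,x)/a^N(t,x)$ form a uniformly integrable family, and $\E R^N(0,x)^2\le C$.
\end{lemma}

\noindent{\bf Proof.} By \eqref{palm},
$$\beta\Big(\frac{k+1}K\Big)\P(\eta_t(x)=k+1)\le\Lambda\,\P(\eta_t(x)=k).$$
Choose $r_1$ with $\beta(r_1)\ge2\Lambda$. Then $\P(\eta_t(x)=\lceil Kr_1\rceil+l)\le2^{-l}$ for $l\ge0$. Since $\beta'$ grows at most polynomially, the moment bounds follow.

In case (S), $R^N=Z^N$ is bounded. In case (P), Hypothesis (i) gives $\beta(\theta r)\le\theta^{m_1}\beta(r)$ for $\theta\le1$, and $\beta(2r)\le2^{m_2}\beta(r)$. Hence
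\begin{equation}\label{doub}
\beta\Big(\frac{k+1}K\Big)\le\beta\Big(\frac{k+2}K\Big)\le C\,\frac{k+1}K\,\alpha(k),\quad\forall k\ge0.
\end{equation}
By \eqref{palm} and \eqref{doub},
$$\E\big[R^N\one_{\{a^N<\varepsilon\}}\big]\le C\,\E\big[\rho^N\one_{\{\beta(\rho^N)<C\varepsilon\rho^N\}}\big].$$
The function $\beta(r)/r$ is bounded away from zero on compact subsets of $(0,\infty)$. So the right-hand side tends to zero with $\varepsilon$, uniformly in $N,t,x$. Since $R^N\le\Lambda/\varepsilon$ on $\{a^N\ge\varepsilon\}$, uniform integrability follows. Lastly, applying \eqref{le} twice and using \eqref{doub}, we get
$$\frac{z_0(x)^2p_x(k)}{\alpha(k)^2}\le C\Big(\frac{k+2}K\Big)^2p_x(k+2),$$
and we sum over $k$. $\Box$

\medskip The next inequality is of a known type (see \cite{Kl}).

\begin{lemma}\label{poi}
For every function $F$ of polynomial growth,
$$\Var F(\eta_0)\le K\sum_x\E\big[R^N(0,x)(F(\eta_0+\delta_x)-F(\eta_0))^2\big].$$
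\end{lemma}

\noindent{\bf Proof.} By the Efron--Stein inequality, it suffices to treat a function $f$ of one variable $X=\eta_0(x)$, with $\lambda=Kz_0(x)>0$. For $k,l$ in the support of $p_x$, set
$$c(k,l)=\Cov(\one_{\{X>k\}},\one_{\{X>l\}})\ge0,\qquad Df(k)=f(k+1)-f(k).$$
By \eqref{le}, $\sum_lc(k,l)\alpha(l)=\Cov(\one_{\{X>k\}},g(X))=\lambda p_x(k)$. The Cauchy--Schwarz inequality now gives
\begin{align*}
\Var f(X)&=\sum_{k,l}c(k,l)Df(k)Df(l)\\
&\le\sum_{k,l}c(k,l)Df(k)^2\frac{\alpha(l)}{\alpha(k)}=\lambda\,\E\frac{Df(X)^2}{\alpha(X)}.\qquad\Box
\end{align*}

\noindent{\bf Proof of Theorem \ref{var}.} Let
$$F(t,\xi)=\E\Big[\int_t^\tau\sum_xg(\eta_s(x))h(x)\,ds\ \Big|\ \eta_t=\xi\Big]$$
and $u(t,x,\xi)=F(t,\xi+\delta_x)-F(t,\xi)$. For fixed $N$, these functions are bounded by a polynomial in the number of particles. That number is conserved and has all moments, so the martingales below are square integrable.

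The jump rates of $\xi+\delta_x$ exceed those of $\xi$ only at $x$, by $N^2\alpha(\xi(x))$ per neighbour. Subtracting the backward Kolmogorov equations for $F$ at $\xi+\delta_x$ and at $\xi$, we therefore obtain
$$\pp_tu+\mathcal Lu+\alpha(\xi(x))(\Delta_Nu+h)=0,\qquad u(\tau)=0.$$
Let the stochastic matrices $P(t,s)$, $s\ge t$, solve $\pp_sP=P\,a^N(s)\Delta_N$ with $P(t,t)=I$. By the last equation,
$$s\mapsto P(t,s)u(s,\cdot,\eta_s)+\int_t^sP(t,r)a^N(r)h\,dr$$
is a martingale. Its value at $s=\tau$ is $v^N(t)$, and so
\begin{equation}\label{cond}
u(t,\cdot,\eta_t)=\E[v^N(t)\,|\,\mathcal F_t].
\end{equation}

Consider now the martingale $\sqrt n\,\E[U_\tau^N(h)-G_\tau^N(\vf_0,\vf)\,|\,\mathcal F_t]$. Its initial value is $F(0,\eta_0)-\sum_x\eta_0(x)\vf_0(x)$, centred. When a particle of the configuration $\xi$ jumps from $x$ to $y$, the martingale jumps by
$$\big(u(t,y,\xi-\delta_x)-\vf(t,y)\big)-\big(u(t,x,\xi-\delta_x)-\vf(t,x)\big).$$
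Hence, by Lemma \ref{poi}, the left-hand side of \eqref{key} is at most
\begin{multline*}
\E\big\<R^N(0),(u(0,\cdot,\eta_0)-\vf_0)^2\big\>\\
+N^{-d}\sum_x\int_0^\tau\E\big[j^N(t,x)\,\Gamma\big(u(t,\cdot,\eta_t-\delta_x)-\vf(t)\big)(x)\big]dt.
\end{multline*}
By Theorem \ref{ibp}, the second term equals $\E\int_0^\tau\<Z^N,\Gamma(u(t,\cdot,\eta_t)-\vf)\>dt$. Now \eqref{key} follows from \eqref{cond}, Jensen's inequality and $\E R^N(0,x)^2\le C$.

Take $\vf_0=\vf=0$, write $h=h^+-h^-$, and use Lemmas \ref{en} and \ref{mom}. This gives the first bound in \eqref{varb}. The second follows from \eqref{dec}, Lemma \ref{poi} and $\E j^N=\E Z^N\le\Lambda$. $\Box$

\section{The hydrodynamic limit}

Set $b^N=Z^N/\sqrt{a^N}$ and $b=z/\sqrt a$.

\begin{theorem}\label{hyd}
For all $t\ge0$ and $\phi\in C(\T)$,
\begin{equation}\label{lln}
\E|\<\rho^N(t)-\rho(t),\phi\>|+\E|\<j^N(t)-z(t),\phi\>|+\E|a^N(t)-a(t)|_1\to0.
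\end{equation}
Moreover, for each $T>0$, we have in probability
\begin{gather}
Z^N\to z\quad\text{in }C([0,T];L^2),\label{Zc}\\
b^N\to b,\quad\nabla_NZ^N\to\nabla z\quad\text{in }L^2(Q_T).\label{Zs}
\end{gather}
\end{theorem}

The convergence of $a^N$ alone would not allow us to pass to the limit in \eqref{v}. Indeed, the sites where $a^N$ is small could have negligible volume and still have positive capacity. The strong convergence \eqref{Zs} rules this out.

\medskip\noindent{\bf Proof.} \emph{Step 1. Local equilibrium.} The functions $\E\rho^N$ and $\E j^N$ are uniformly bounded, and $\pp_t\E\rho^N=\Delta_N\E j^N$. So, along a subsequence, $\E\rho^N(t)\to\tilde\rho(t)$ weakly for all $t$, where $\tilde\rho$ is bounded and weakly continuous. By \eqref{varb}, $\<\rho^N(t),\phi\>\to\<\tilde\rho(t),\phi\>$ in probability.

Fix $t$ and let $\nu^N=dx\otimes\delta_{\rho^N(t,x)}(dr)$. By Lemmas \ref{en} and \ref{mom}, the pairs $(\nu^N,Z^N(t))$ are tight, for the narrow topology and the $L^2$ topology respectively. Let $(\nu,Z)$ be a limit in law. Write $\nu=dx\otimes\nu_x(dr)$ and $\hat Z=\E[Z\,|\,\nu]$.

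Let $f\in C_c(\T\times\mathbb R)$. Let $\Xi(\nu)$ be a bounded Lipschitz function of finitely many integrals of bounded continuous functions against $\nu$. Removing one particle changes $\Xi(\nu^N)$ by $O(N^{-d})$. We apply \eqref{palm} with $H=f(x,\rho^N(x))\Xi(\nu^N)$, average over $x$ and let $N\to\infty$. With $\kappa=\lim1/K_N$, this gives
$$\E\Big[\Xi(\nu)\int\beta(r)f(x,r-\kappa)\,d\nu\Big]=\E\Big[\Xi(\nu)\int\hat Z(x)f(x,r)\,d\nu\Big].$$
Thus, almost surely and for a.e. $x$,
$$\int\beta(r)f(r-\kappa)\,\nu_x(dr)=\hat Z(x)\int f(r)\,\nu_x(dr),\quad\forall f\in C_c(\mathbb R).$$
In case (P), this says that $\nu_x$ is the Dirac mass at $\beta^{-1}(\hat Z(x))$. In case (S), $\nu_x$ is the law of $1+{\rm Poisson}(\hat Z(x))$ if $\hat Z(x)>0$, and it is carried by $\{0,1\}$ otherwise. In all cases,
$$\hat Z(x)=\int\beta\,d\nu_x=\beta\Big(\int r\,d\nu_x\Big)=\beta(\tilde\rho(t,x)).$$
Here and below, Lemma \ref{mom} justifies passing to the limit with functions of polynomial growth.

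It follows that $\<j^N(t),\phi\>\to\<\beta(\tilde\rho(t)),\phi\>$ in $L^1(\P)$, and so $\tilde\rho_t=\Delta\beta(\tilde\rho)$. Also $\beta(\tilde\rho(0))=z_0$, and $\tilde\rho(0)=0$ a.e. on $\{z_0=0\}$ by (ii) and (iii). Hence $\tilde\rho(0)=\rho_0$, and $\tilde\rho=\rho$ by uniqueness. So the first two terms in \eqref{lln} tend to zero along the full sequence. In particular, $\E Z^N(t)\to z(t)$ weakly.

\medskip\emph{Step 2. Convergence of $a^N$.} In case (P), $\nu_x=\delta_{\rho(t,x)}$. So $\rho^N(t)\to\rho(t)$ in measure for $\P\otimes dx$, and the claim follows from the continuity of $\beta'$ and Lemma \ref{mom}.

In case (S), $a^N=\one_{\{\eta\ge1\}}$ and $\nu_x(\{0\})=0$ where $z(t)>0$. It therefore suffices to show that $\rho(t)=0$ a.e. on $\{z(t)=0\}$. The function $\min(\rho,1)=\rho-z$ is the weak limit of $\E a^N$, and so it is nondecreasing in $t$. If $z(s)>0$ on a ball, then $\rho=1+z$ there at all later times, and $z$ solves the heat equation there. The strong maximum principle gives
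\begin{equation}\label{mono}
\{z(s)>0\}\subset\{z(t)>0\},\quad0\le s\le t.
\end{equation}
Hence $\rho_0$ and $w=\int_0^tz\,ds$ vanish on $\{z(t)=0\}$. Since $\Delta w=\rho(t)-\rho_0$ is bounded, $w\in H^2$, and $\Delta w=0$ a.e. on $\{w=0\}$. This proves \eqref{lln}.

\medskip\emph{Step 3. The limit points of $Z^N$ solve \eqref{zeq}.} By \eqref{enZ},
$$|Z^N(t)-Z^N(s)|_1\le C|t-s|^{1/4}\|a^N\|_{L^2(Q_T)}^{1/2}.$$
So $Z^N$ is tight in $C([0,T];L^2)$. Let $Z$ now denote a limit in law in this space. Then
$$Z\ge0,\qquad Z(0)=z_0,\qquad|\nabla Z(t)|_2\le|\nabla z_0|_2,\qquad\E Z=z.$$
For $\delta>0$, we have $\Delta_N(Z^N\vee\delta)\ge\one_{\{Z^N>\delta\}}\Delta_NZ^N$. Hence, for $0\le\chi\in C_0^\infty(\Omega\cap Q_T)$,
$$\iint(Z^N\vee\delta)\Big(\Delta_N\chi+\pp_t\frac\chi a\Big)\ge\iint\chi\one_{\{Z^N>\delta\}}\Big(1-\frac{a^N}a\Big)\Delta_NZ^N.$$
By \eqref{enZ}, the square of the right-hand side is at most $C_\chi\delta^{-1}\iint R^N(a-a^N)^2$. This integrand tends to zero in measure. It is bounded by $CR^N+2\Lambda a^N$, and so it is uniformly integrable. Letting $N\to\infty$ and then $\delta\to0$, we get
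$$\iint Z\Big(\Delta\chi+\pp_t\frac\chi a\Big)\ge0\quad\text{a.s.}$$
By \eqref{zeq}, this random variable has mean zero, so it vanishes. Thus, almost surely, $Z$ solves $Z_t=a\Delta Z$ in $\Omega\cap Q_T$, and it is smooth there by hypoellipticity.

\medskip\emph{Step 4. Proof of \eqref{Zc}.} Since $\E Z=z$, it suffices to show that $Z\ge z$. Fix $\delta>0$ and let $y=(z-Z-\delta)^+$. This function vanishes on $\{z\le\delta\}$, so it is locally Lipschitz in $Q_T$. Choose $\tilde a$ smooth for $t>0$, bounded between positive constants and equal to $a$ on $\{z\ge\delta\}$.

For $s>0$, let $\tilde y$ solve $\tilde y_t=\tilde a\Delta\tilde y$ on $(s,T)\times\T$ with $\tilde y(s)=y(s)$. Then $\tilde y\ge0$. On the set $\{y>\tilde y\}$, the difference $y-\tilde y$ solves the same equation, so $y\le\tilde y$ by the maximum principle. Moreover, $2\iint\tilde y_t^2/\tilde a\le|\nabla y(s)|_2^2$. Therefore,
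$$|y(t)|_2\le C\|z(s)-Z(s)\|_{H^1},\quad s<t<T.$$
As $s\to0$, both $z(s)$ and $Z(s)$ tend to $z_0$ in $L^2$, and the norms of their gradients do not exceed $|\nabla z_0|_2$. So they converge in $H^1$. Hence $y=0$, and \eqref{Zc} follows.

\medskip\emph{Step 5. Proof of \eqref{Zs}.} The functions $(b^N)^2=Z^NR^N$ are uniformly integrable. They converge to $b^2$ in measure on $\Omega$ by Steps 2 and 4, and to zero outside $\Omega$ because $Z^N\to0$ there. Hence $b^N\to b$ in $L^2(Q_T)$ in probability.

Pass to a subsequence along which this convergence, \eqref{Zc}, and $a^N\to a$ in $L^1(Q_T)$ all hold almost surely. By \eqref{Z} and \eqref{zeq}, each weak $L^2$ limit point of $\sqrt{a^N}\Delta_NZ^N$ equals $\sqrt a\,\Delta z$ in $\Omega$. Thus $z\Delta z\in L^1(\Omega\cap Q_T)$ and
$$\iint|\nabla_NZ^N|^2=-\iint b^N\sqrt{a^N}\Delta_NZ^N\to-\iint_{\Omega\cap Q_T}z\Delta z=\iint|\nabla z|^2.$$
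For the last equality, integrate $(z-\delta)^+\Delta z$ by parts and let $\delta\to0$. Together with the weak convergence of the gradients, this completes the proof. $\Box$

\section{The existence and uniqueness of admissible solutions to the linearized equation}

\begin{theorem}\label{lin}
For all $\tau>0$ and $h\in C(\T)$, there is a unique admissible solution $\psi=\psi^{\tau,h}$. For $\tau\le T$ and $v=v^{\tau,h}$, we have
\begin{equation}\label{linb}
\begin{gathered}
B_\delta(\psi)\le2\delta|h|_1,\\
\|\sqrt a\,\psi\|_{L^2(Q_\tau)}+\sup_t\big(|v(t)|_\infty+|\nabla v(t)|_2\big)\le C_T|h|_\infty.
\end{gathered}
\end{equation}
If $0\le h\le1$, then $\E\sup_t|v^N(t)-v(t)|_4^4\to0$ and, for all $\vf\in C^\infty(\overline Q_\tau)$,
\begin{equation}\label{enc}
\E\int_0^\tau\<Z^N,\Gamma(v^N-\vf)\>\,dt\to2\iint_{Q_\tau}z|\nabla(v-\vf)|^2.
\end{equation}
\end{theorem}

\noindent{\bf Proof.} Define $\zeta_\delta$ by $\zeta_\delta(0)=\zeta_\delta'(0)=0$ and $\zeta_\delta''=\delta^{-1}\one_{(\delta,2\delta)}$. Then $0\le r-\zeta_\delta(r)\le2\delta$ for $r\ge0$ and, by \eqref{zeq},
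\begin{equation}\label{cut}
(\pp_t-a\Delta)\zeta_\delta(z)=-a\,\zeta_\delta''(z)|\nabla z|^2.
\end{equation}
For $\theta\in C_0^\infty((0,\infty))$, the function $\theta(t)\zeta_\delta(z)$ belongs to $W^{2,\infty}$ and has compact support in $\Omega$. By mollification, it may be used as a test function. Uniqueness is a consequence of the following lemma.

\begin{lemma}\label{uni}
Let $\psi\in L^1_{\rm loc}(\Omega)$ vanish for large $t$, satisfy \eqref{bc}, and solve $\psi_t+\Delta(a\psi)=0$ in $\mathcal D'(\Omega)$. Then $\psi=0$.
\end{lemma}

\noindent{\bf Proof.} The function $\psi$ is smooth by hypoellipticity. Kato's inequality gives $|\psi|_t+\Delta(a|\psi|)\ge0$ in $\Omega$. Testing with $\zeta_\delta(z)$ on $\{t>s\}$ and using \eqref{cut}, we obtain
$$\int_\T|\psi(s)|\,\zeta_\delta(z(s))\,dx\le B_\delta(\psi),\quad\forall s>0.$$
It remains to let $\delta\to0$. $\Box$

\medskip\noindent{\bf Proof of Theorem \ref{lin} (continued).} By linearity, we may assume that $0\le h\le1$. Take a subsequence along which \eqref{Zc}, \eqref{Zs} and $a^N\to a$ in $L^1(Q_\tau)$ hold almost surely, and fix such a realization. Then $A_N$ is bounded and, by \eqref{env},
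$$|v^N(t)-v^N(s)|_1^2\le C\int_s^t|a^N|_1\,dr.$$
So, along a further subsequence,
$$\begin{array}{ll}
v^N\to v&\text{boundedly and in }C([0,\tau];L^2),\\
\nabla_Nv^N\to\nabla v,\quad\sqrt{a^N}\psi^N\to\Theta&\text{weakly in }L^2(Q_\tau).
\end{array}$$
Set $\psi=\Theta/\sqrt a\ge0$ on $\Omega\cap Q_\tau$, and $\psi=0$ elsewhere. Since $\sqrt{a^N}\to\sqrt a$ and $b^N\to b$ strongly in $L^2(Q_\tau)$, we have
\begin{equation}\label{wl}
a^N\psi^N\to a\psi,\qquad Z^N\psi^N\to z\psi\quad\text{weakly in }L^1(Q_\tau).
\end{equation}
In particular, $v_t=-a\psi$ and $v(\tau)=0$, in agreement with \eqref{vdef}.

\medskip\emph{The equation.} For $\chi\in C^\infty(\overline Q_\tau)$,
$$\iint\chi Z^N(\psi^N-h)=-\iint\nabla_N(\chi Z^N)\cdot\nabla_Nv^N.$$
Using \eqref{wl} and the strong convergence of $\nabla_NZ^N$, we get
\begin{equation}\label{glob}
\iint_{Q_\tau}\chi z(\psi-h)=-\iint_{Q_\tau}\nabla(\chi z)\cdot\nabla v.
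\end{equation}
Now let $\chi\in C_0^\infty(\Omega)$ and apply \eqref{glob} to the test function $\chi_t/z$. Then
$$\iint\psi\chi_t=\int h\chi(\tau)+\iint v\Delta\chi_t=\int h\chi(\tau)+\iint a\psi\Delta\chi,$$
which is \eqref{weak}.

\medskip\emph{The boundary condition.} The equations for $Z^N$ and $\psi^N$ are adjoint to each other, so $\<Z^N(t),\psi^N(t)\>=\<Z^N(\tau),h\>$. By \eqref{wl},
\begin{equation}\label{cons}
\int_\T z(t)\psi(t)\,dx=\int_\T z(\tau)h\,dx,\quad\text{a.e. }t\in(0,\tau).
\end{equation}
Take $\chi=\theta\zeta_\delta(z)$ in \eqref{weak}, with $\theta$ nondecreasing on $(0,\tau]$ and $\theta(\tau)=1$. By \eqref{cut}, \eqref{cons} and $\psi\ge0$,
\begin{align*}
\iint\theta a\psi\,\zeta_\delta''(z)|\nabla z|^2&=\iint\theta'\psi\,\zeta_\delta(z)-\int h\,\zeta_\delta(z(\tau))\\
&\le\int h\big(z(\tau)-\zeta_\delta(z(\tau))\big)\le2\delta|h|_1.
\end{align*}
Letting $\theta\uparrow1$ on $(0,\tau]$ gives $B_\delta(\psi)\le2\delta|h|_1$. So $\psi$ is admissible, and the other bounds in \eqref{linb} follow from \eqref{env}.

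\medskip\emph{The energy.} Since $\Gamma(f)=\Delta_N(f^2)-2f\Delta_Nf$, we have
$$\iint Z^N\Gamma(v^N)=-\iint\nabla_NZ^N\cdot\nabla_N\big((v^N)^2\big)-2\iint v^NZ^N(\psi^N-h).$$
Here $\nabla_N((v^N)^2)\to2v\nabla v$ weakly, and $v^Nb^N\to vb$ strongly, in $L^2(Q_\tau)$. So the right-hand side tends to
$$-2\iint v\nabla z\cdot\nabla v-2\iint vz(\psi-h).$$
By bounded approximation in $L^2(0,\tau;H^1)$, \eqref{glob} holds for $\chi=v$. It shows that this limit equals $2\iint z|\nabla v|^2$. The remaining terms of $\iint Z^N\Gamma(v^N-\vf)$ pass to the limit by the weak convergence of $\nabla_Nv^N$.

By Lemma \ref{uni}, the limits depend neither on the realization nor on the subsequence. So the asserted convergences hold in probability. They hold in the mean by \eqref{env}, because all moments of $A_N$ are bounded. $\Box$

\begin{remark}\label{meas}\rm
For $0\le h\le1$, the map $\tau\mapsto v^{\tau,h}$ is the pointwise limit of the continuous maps $\tau\mapsto\E v^N$. Also $\psi^{\tau,h}=\Delta v^{\tau,h}+h$ in $\Omega\cap Q_\tau$. So both depend measurably on $\tau$, and we take measurable versions of the fields \eqref{limit}.
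\end{remark}

\section{The central limit theorem}

We can now prove the main result.

\begin{theorem}\label{clt}
Let $d\ge1$ and assume Hypotheses {\rm(i)--(iii)}. Then the finite-dimensional distributions and the covariances of
$$\big(Y^N_t(\phi),U^N_t(h)\big),\qquad t\ge0,\ \phi\in C^\infty(\T),\ h\in C(\T),$$
converge to those of the Gaussian field \eqref{limit}. Moreover, $(Y^N,U^N)\to(Y,U)$ in law in $L^2(0,T;H^{-k})^2$, for all $T>0$ and $k>\frac d2+2$.
\end{theorem}

In particular, $Y^N_t(\phi)$ is asymptotically normal with variance
$$\int_\T\sigma_0^2f(0)^2dx+2\int_0^t\!\!\int_\T\beta(\rho)|\nabla f|^2dx\,ds,\qquad f=\phi+v^{t,\Delta\phi}.$$

\noindent{\bf Proof.} We begin with the initial field. Let $X=\eta_0(x)$ and $\bar X=X-\E X$. By \eqref{le},
$$\Cov(X,g(X))=Kz_0(x),\qquad\Var g(X)=Kz_0(x)\,\E\alpha(X).$$
The Cauchy--Schwarz inequality and Lemma \ref{poi} therefore give
$$\frac{Z^N(0,x)}{\E a^N(0,x)}\le\frac{\Var X}K\le\E R^N(0,x)\le C.$$
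By \eqref{lln} and Lemma \ref{mom}, the lower bound and $\E R^N(0,\cdot)$ both tend to $\sigma_0^2$ in measure on $\{z_0>0\}$. At almost every other point they vanish for large $N$, by (ii). Applying Lemma \ref{poi} to $\bar X^2$, we also get
$$\Var(\bar X^2)\le CK(1+\E\bar X^4)^{1/2},$$
whence $\E\bar X^4\le CK^2$. By Lyapunov's theorem, $Y_0^N(\vf_0)$ is asymptotically normal with variance $\int\sigma_0^2\vf_0^2$.

Next, let $\vf$ be smooth in $x$ and piecewise smooth in $t$. The martingale $\int_0^\cdot\<\vf,dM^N\>$ has jumps of size $O(N^{-1}n^{-1/2})$. By \eqref{lln}, its bracket converges in $L^1(\P)$ to the deterministic function $2\int_0^\cdot\!\int z|\nabla\vf|^2$. We apply the martingale central limit theorem \cite[Chapter VIII]{JS} conditionally on $\eta_0$. It shows that any finite family of variables $G^N_\tau(\vf_0,\vf)$ converges jointly in law, with its covariances, to the family
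$$G_\tau(\vf_0,\vf)=\int_\T\sigma_0\vf_0\,dW_0+\int_0^\tau\!\!\int_\T\sqrt{2z}\,\nabla\vf\cdot dW.$$

Let $0\le h\le1$ and $v=v^{\tau,h}$. By Theorems \ref{var} and \ref{lin},
$$\limsup_{N\to\infty}\E\big|U^N_\tau(h)-G^N_\tau(\vf_0,\vf)\big|^2\le C|v(0)-\vf_0|_4^2+2\iint_{Q_\tau}z|\nabla(v-\vf)|^2.$$
The same bound holds for $\E|G(v)-G_\tau(\vf_0,\vf)|^2$. It can be made arbitrarily small by the choice of smooth $\vf_0$ and $\vf$. Such an approximation extends to all $h\in C(\T)$ by linearity. It extends to $Y_t^N(\phi)$ by \eqref{dec}, because $U_t^N(\Delta_N\phi-\Delta\phi)\to0$ in $L^2(\P)$ by \eqref{varb}. This proves the first assertion.

For the second, take an orthonormal basis of $L^2(0,T;H^{-k})^2$ made of products of trigonometric functions of $t$ and $x$. Each coordinate of $(Y^N,U^N)$ is then a time integral. Approximate it by sampling at $l$ independent uniform times. By \eqref{varb}, the mean square error is $O(1/l)$, uniformly in $N$. So the coordinates converge jointly in law.

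By \eqref{varb}, the convergence of the covariances and dominated convergence, the second moment of each coordinate converges. Since $k>\frac d2+2$, so does the second moment of the norm, with a finite limit. Hence the tails of the expansion are uniformly small in mean square, and the convergence in law follows. $\Box$

\begin{remark}\rm
The fields are centred at their expectations. We do not estimate $\E\rho^N-\rho$. In general, it cannot be $o(n^{-1/2})$ for $d\ge4$, even for independent random walks, because of the discretization error of order $N^{-2}$. We also do not claim tightness in the Skorokhod topology, and we do not treat the drift terms considered in \cite{BR}.
\end{remark}

\section{Fluctuations of the free boundary}

Let $M_t(\phi)=\int_0^t\int_\T\sqrt{2z}\,\nabla\phi\cdot dW$. The next result makes \eqref{spde} precise.

\begin{theorem}\label{fb}
We have $Y_t=Y_0+\Delta U_t+M_t$. Moreover, almost surely and in the sense of distributions on $(0,\infty)\times\T$,
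$$\pp_tU=aY\ \text{ in }\Omega,\qquad U=0\ \text{ outside }\overline\Omega.$$
\end{theorem}

\noindent{\bf Proof.} The first identity is contained in \eqref{limit}. If $h$ vanishes on $\{z(t)>0\}$, then $\psi^{t,h}=0$ by Lemma \ref{uni}. This gives the last assertion.

Let $\chi\in C_0^\infty(\Omega\cap Q_T)$ and set
$$f=-\chi_t-\Delta(a\chi),\qquad\Psi=\int_0^T\psi^{t,f(t)}dt.$$
The integral exists by \eqref{linb} and Remark \ref{meas}. By \eqref{weak} and \eqref{linb}, $\Psi-\chi$ satisfies the assumptions of Lemma \ref{uni}. So $\Psi=\chi$, and
$$\int_0^Tv^{t,f(t)}(s)\,dt=\int_s^T(a\chi)(t)\,dt,\quad0\le s\le T.$$
Applying $G$ to both sides, we obtain
$$\int_0^TU_t(f(t))\,dt=\int_0^T(Y_0+M_t)\big((a\chi)(t)\big)\,dt.$$
By the first identity, this is $-\int U_t(\chi_t)\,dt=\int Y_t(a\chi)\,dt$, as claimed. $\Box$

\medskip In case (S), the cluster at time $t$ is the set of occupied sites. Its fluctuation field is
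$$S^N_t(\phi)=N^{d/2}\big\<\one_{\{\eta_t\ge1\}}-\P(\eta_t\ge1),\phi\big\>.$$

\begin{corollary}\label{idla}
In case {\rm(S)}, for all $d\ge1$ and $k>\frac d2+2$, $S^N$ converges in law in $H^{-1}(0,T;H^{-k})$ to the Gaussian distribution $S=Y-\pp_tU$. Almost surely, $S$ is supported by the free boundary $\pp\Omega\cap Q_T$. If $Q_T\setminus\overline\Omega\ne\emptyset$, then $S$ is not identically zero.
\end{corollary}

\noindent{\bf Proof.} Since $\one_{\{\eta\ge1\}}=\eta-g(\eta)$, we have $S^N=Y^N-\pp_tU^N$. So the convergence follows from Theorem \ref{clt}. As $a=1$ in $\Omega$, Theorem \ref{fb} gives $S=0$ there.

Suppose that $z(t)$ vanishes near the support of $\phi$. By \eqref{mono}, so does $z(s)$ for all $0\le s\le t$. Hence $Y_0(\phi)=M_t(\phi)=U_t(\Delta\phi)=0$. Thus $Y$ and $S$ vanish outside $\overline\Omega$.

Finally, suppose that $S=0$ almost surely. Since $A_N\le\tau$ in \eqref{env}, we have $U_t(h)\to0$ in $L^2(\P)$ as $t\to0$. So $U_t=\int_0^tY_s\,ds$, and $Y$ solves $dY=\Delta Y\,dt+dM$ on the whole torus. Because $M$ is independent of $Y_0$, this yields, for a.e. $t\in(0,T)$,
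$$\E|Y_t(\phi)|^2\ge\int_\T z_0\,(e^{t\Delta}\phi)^2dx>0$$
whenever $0\le\phi\not\equiv0$. This contradicts $Y=0$ on the nonempty open set $Q_T\setminus\overline\Omega$. $\Box$

\end{document}
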